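\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\J}{\mathbf{J}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\oZ}{\overline{Z}}

\title{Approximating the partition function of the Sherrington-Kirkpatrick model beyond polynomial accuracy is hard on average}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the accuracy to which the partition function of the Sherrington-Kirkpatrick model can be computed in polynomial time in the high-temperature phase. For every inverse temperature $\beta<1$ and every fixed $K$, recent algorithms reach relative error $n^{-K}$. We prove that no polynomial time algorithm reaches relative error $n^{-\omega(1)}$, even on an arbitrarily small constant fraction of the inputs. The only assumption is a worst-case one, the randomized and nonuniform form of $\mathrm{FPT}\neq\mathrm{W}[1]$. The lower bound holds for both Gaussian and Rademacher couplings. Every query made by our reduction has the law of the model, and the worst-case instance is encoded in the way the queries differ from one another. The ingredients are a gadget built from the higher cumulants of a spin, a second moment bound on spin correlations, Lin's hardness theorem for approximating cliques, and a list-decoding argument on a grid of queries.

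Under the same assumption, we show that for Rademacher couplings the exact computation of the partition function is hard on average at every temperature, a case left open by Gamarnik and K{\i}z{\i}lda\u{g}. We also show that inverse polynomial accuracy is the limit of polynomial time for the permanent of a uniformly random $0/1$ matrix.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about how many digits of the partition function of the Sherrington-Kirkpatrick (SK) model \cite{SK75} an efficient algorithm can compute on a typical input. The model has $n$ spins, an inverse temperature $\beta>0$, and couplings $\J=(J_{ij}:1\le i<j\le n)$. The couplings are iid, and are either standard normal or uniform on $\{-1,1\}$ (Rademacher). The partition function is
\begin{equation}\label{eq:Z}
Z(\J)=\sum_{\sigma\in\{-1,1\}^n}\exp\Big(\frac{\beta}{\sqrt n}\sum_{i<j}J_{ij}\sigma_i\sigma_j\Big).
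\end{equation}

Gamarnik and K{\i}z{\i}lda\u{g} \cite{GK21} proved that, for Gaussian couplings, computing the partition function exactly is $\#P$-hard on average. They asked whether approximating it within a factor $1\pm\epsilon$ is hard as well, and whether any such result holds for Rademacher couplings. Since then the high-temperature phase $\beta<1$ has been settled on the algorithmic side. Bencs, Huang, Lee, Liu and Regts \cite{BHLLR25} gave a quasipolynomial time approximation algorithm. Harbuzova, Lepsveridze, Majid and Moitra \cite{HLMM26} then reached relative error $\epsilon$, with high probability over Gaussian couplings, in $(n/\epsilon)^{O(1)}$ arithmetic operations; they report a concurrent result of Schmidhuber and Zlokapa. Thus $O(\log n)$ digits of $Z$ are easy to compute, while $Z$ itself is hard. The question is where the transition occurs.

Our main result is that it occurs immediately after $O(\log n)$ digits. We work under the following worst-case assumption.

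\begin{hypothesis}\label{hyp}
For every $\alpha$ there is an integer $k$ such that no randomized algorithm running in time $O(m^\alpha)$ decides, with error probability at most $1/3$, whether an $m$-vertex graph has a clique of size $k$.
\end{hypothesis}

Since Clique is complete for $\mathrm W[1]$ \cite{DF95}, this is the conjecture $\mathrm{FPT}\ne\mathrm W[1]$, in the form that allows randomness and a separate algorithm for each $k$. We do not use the Exponential Time Hypothesis; see \cite{KPSXZ26} for the current standing of the two assumptions.

Under Hypothesis \ref{hyp} we prove, for every $\beta\in(0,1)$ and both coupling laws, that no polynomial time algorithm approximates $Z$ to relative error $n^{-\omega(1)}$ with probability bounded away from zero (Theorem \ref{thm:main}). For Gaussian couplings this matches \cite{HLMM26}. Relative error $n^{-K(n)}$ is attainable in polynomial time if $K(n)$ is bounded, and is not if $K(n)\to\infty$, however slowly.

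The method of \cite{GK21} belongs to a line of work on the permanent \cite{Lip91,GS92,FL96,CPS99,AA13}. There one joins a worst-case input to random inputs by a curve, and recovers the restriction of the function to that curve by polynomial interpolation. This needs a large field or a continuous distribution, so it does not apply to Rademacher couplings. It also magnifies errors. A robust version due to Bouland, Datta, Fefferman and Hern\'andez \cite{BDFH25} handles errors that are smaller than the typical size of a Gaussian permanent by a factor $\exp(-n^{\delta})$, which is still far from inverse polynomial. A second line of work gives worst-case to average-case reductions for counting a fixed subgraph in a random graph \cite{GR18,BBB19,DLW20,HS21}. It is the closest to ours, since the terms of the high-temperature expansion of $Z$ are signed subgraph counts. Those reductions use exact counts. We have to isolate one such count from approximate values of the whole sum, given by an algorithm that may be wrong on most inputs.

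Our reduction proceeds as follows. Given a graph $G$, we reserve a small set of spins and select $d=k^2$ disjoint groups of couplings among them, arranged according to the edges of $G$. We draw two independent versions of each group, and form the alternating sum of $Z$ over the $2^d$ combinations. Each combination has exactly the law of the SK model. The alternating sum removes all terms of the expansion of $Z$ except those that use every group. A gadget then makes the leading remaining terms correspond to the $k$-cliques of $G$. The gadget uses the even-parity construction of Cai, F\"urer and Immerman \cite{CFI92}, which Curticapean \cite{Cur24} has used to filter subgraph counts.

All other terms carry correlations between distinct spins, which are polynomially small when $\beta<1$. These terms are numerous, and in general they would swamp the cliques. They do not if $G$ has no clique of size even $k/2$, because then each of them involves many correlations. By a theorem of Lin \cite{Lin21}, this gap costs nothing.

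Finally, we handle a small success probability by testing several graphs on a single grid of queries. We show that only a few patterns of answers are consistent with a dense part of the grid. A short list of patterns suffices to find a clique, by the pruning argument familiar from membership comparable sets \cite{BKS95,Ogi95,AA96}.

In the second part of the paper we replace smallness by divisibility. This removes the restriction on the temperature, and shows that exact computation with Rademacher couplings is hard on average for every $\beta>0$ (Theorem \ref{thm:exact}). In the third part we apply the method to the permanent of a random $0/1$ matrix (Theorem \ref{thm:perm}), where it matches the approximation scheme of Jerrum, Sinclair and Vigoda \cite{JSV04}. We do not prove hardness of approximation for $\beta\ge1$, and our assumption is stronger than $P\ne\#P$. We return to both points in Section \ref{sec:conclusion}.

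We end this section with notation. We write $[n]=\{1,\dots,n\}$, and $(n)_j=n(n-1)\cdots(n-j+1)$. The size of a largest clique of $G$ is $\operatorname{cl}(G)$. For a family $(z_i)$ and a set $T$ of indices, $z^T=\prod_{i\in T}z_i$. For $\varepsilon\in\{0,1\}^d$, $|\varepsilon|$ is the number of ones. For a random variable $X$, $\|X\|_2=(\E X^2)^{1/2}$.

\section{Average-Case Hardness of Approximation at High Temperature}\label{sec:approx}

\subsection{Model and the Main Result}

Algorithms are randomized, and their outputs are rational numbers. Success probabilities are taken over both the input and the coins of the algorithm. A Gaussian coupling is supplied as a stream of binary digits, and reading a digit takes one step.

\begin{theorem}\label{thm:main}
Assume Hypothesis \ref{hyp}. For every $\alpha\ge1$ there is a constant $K$, depending only on $\alpha$, with the following property. Let $0<\beta<1$, let the couplings be Gaussian or Rademacher, and let $\A$ be an algorithm running in time $O(n^\alpha)$. Then
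\[
\liminf_{n\to\infty}\ \pr\big(|\A(\J)-Z(\J)|\le n^{-K}Z(\J)\big)=0 .
\]
\end{theorem}

In the Gaussian case, the entries of our queries will be standard normal variables that are explicit piecewise linear functions of independent standard normal variables. The digits that $\A$ can read may therefore be sampled in time $n^{O(\alpha)}$, up to an error of $2^{-n}$ in total variation. We ignore this error below.

\subsection{Proof of Theorem \ref{thm:main}}

We start from the hardness of approximating cliques.

\begin{theorem}[Lin \cite{Lin21}]\label{thm:lin}
There is an absolute constant $C_1$ such that for every $k_0$ there are an integer $k$ and an algorithm with the following property. It maps an $h$-vertex graph $H$ to a graph $G$ in time $O(h^{C_1})$. If $\operatorname{cl}(H)\ge k_0$ then $\operatorname{cl}(G)\ge k$, and otherwise $\operatorname{cl}(G)\le k/2$.
\end{theorem}

Replacing each vertex of $G$ by two adjacent twins doubles the clique number, so we may take $k$ even. We say that $G$ has \emph{type} $1$ if $\operatorname{cl}(G)\ge k$, and type $0$ if $\operatorname{cl}(G)\le k/2$. The core of the proof is the following proposition, which uses no complexity assumption.

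\begin{proposition}\label{prop:main}
Let $k\ge2$ be even and let $p>0$. Suppose that $\A$ runs in time $O(n^\alpha)$ and, for all large $n$, approximates $Z(\J)$ to relative error $n^{-k^2-1}$ with probability at least $p$. Then there are an integer $\ell$ and a randomized algorithm that does the following. Given $2\ell$ graphs with at most $m$ vertices, each of type $0$ or $1$, it outputs at most $\ell$ vectors in $\{0,1\}^{2\ell}$. For large $m$, the vector of types is among them with probability at least $1-e^{-pm/32}$. The running time is $O(m^{C_2\alpha})$, where $C_2$ is an absolute constant.
\end{proposition}

Let us first deduce the theorem. Fix $k_0$, take $k$ from Theorem \ref{thm:lin}, and suppose that an algorithm as in the proposition exists. We use it to search for a $k_0$-clique in an $h$-vertex graph $H$.

Describe a clique by the $k_0\lceil\log_2h\rceil$ bits that name its vertices. For a prefix $\pi$ of such a string, let $H_\pi$ be the following $k_0$-partite graph. Its $i$th part has a copy of each vertex of $H$ whose name is compatible with $\pi$ in position $i$. Copies in different parts are joined when the vertices are adjacent in $H$. Then $\pi$ extends to a description of a clique if and only if $\operatorname{cl}(H_\pi)\ge k_0$. Let $G_\pi$ be the image of $H_\pi$ under Theorem \ref{thm:lin}. These graphs have at most $m$ vertices, where $h\le m=O(h^{C_1})$.

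We maintain at most $\ell$ prefixes, starting from the empty one. At each stage we append a bit to each prefix in both ways, and apply the proposition to the resulting graphs $G_\pi$, repeating some if there are fewer than $2\ell$. For each nonzero vector in the output we keep one prefix at which it has a $1$. If some prefix was extendable before the stage and the output contains the vector of types, then some prefix is extendable after the stage. At the end we check the remaining strings directly. This decides whether $\operatorname{cl}(H)\ge k_0$ with error probability $o(1)$, in time $O(h^{C_3\alpha})$ for an absolute constant $C_3$. Choose $k_0$ by applying Hypothesis \ref{hyp} to the exponent $C_3\alpha$. Theorem \ref{thm:main} follows with $K=k^2+1$.

\medskip
The rest of this section proves Proposition \ref{prop:main}. Set
\[
L=\lceil4/p\rceil,\qquad \ell=\lceil 8L/p\rceil,\qquad r=2\ell,\qquad d=k^2,\qquad n=2m^{40}+1,\qquad \theta=\beta/\sqrt n .
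\]
Replace each input graph by the disjoint union of $R$ copies of itself, where $R$ is a constant chosen at the end. This does not change the types. Call the resulting graphs $G_1,\dots,G_r$. From now on $C$, and the constants in $O(\cdot)$, may depend on $k,p,\beta,R$ and the coupling law. All estimates are for $m\to\infty$ and are uniform in the graphs.

\paragraph{Clusters and blocks.}
Introduce $2k$ \emph{slots}, named $1,\dots,k$ and $1',\dots,k'$. A \emph{color} is a pair $c=\{v,w'\}$ with $v,w\in[k]$. There are $d$ colors, and each slot belongs to $k$ of them. For a slot $v$, primed or not, let $\Omega_v$ be the set of sign vectors $\omega=(\omega_c)_{c\ni v}$ with $\prod_c\omega_c=1$.

For each $g\in[r]$, each slot $v$ and each vertex $a$ of $G_g$, reserve a \emph{cluster} $(g,v,a)$ of $2^{k-1}$ sites of $[n]$, labelled by $\Omega_v$. The clusters are disjoint. Their union $S$ has size $O(m)$. A coupling is \emph{inner} if both of its sites lie in $S$, and \emph{outer} otherwise.

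For $c=\{v,w'\}$, call a pair $(a,b)$ of vertices of $G_g$ \emph{admissible} if $v=w$ and $a=b$, or if $v\ne w$ and $a,b$ are adjacent. Each admissible pair defines a \emph{block} $e=(g,c,a,b)$, which consists of the couplings between the clusters $(g,v,a)$ and $(g,w',b)$. Distinct blocks are disjoint. The \emph{pattern} $\Pi_e$ is the array supported on the block with entries
\[
\Pi_e(\omega,\omega')=\omega_c\,\omega'_c,\qquad \omega\in\Omega_v,\ \omega'\in\Omega_{w'} .
\]

We extract one uniform sign from each block. Let $X$ be the array of couplings in block $e$. We write $X=X^\circ+h_ex_e\Pi_e$ as follows.
\begin{itemize}
\item In the Gaussian case, let $X=X^\circ+\zeta\Pi_e$ with $X^\circ$ orthogonal to $\Pi_e$. Put $h_e=|\zeta|$ and $x_e=\operatorname{sign}\zeta$.
\item In the Rademacher case, if $X=\pm\Pi_e$, put $X^\circ=0$ and $h_e=1$, and let $x_e$ be the sign. Otherwise put $X^\circ=X$ and $h_e=0$, and let $x_e$ be a fresh uniform sign.
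\end{itemize}
In both cases $x_e$ is uniform and independent of $(X^\circ,h_e)$. The $h_e$ are iid, and their law depends only on $k$ and the coupling law. It has finite moments and is not concentrated at $0$. Altogether
\begin{equation}\label{eq:Jx}
\J=\J^\circ+\sum_e h_ex_e\Pi_e .
\end{equation}
Keeping $\J^\circ$ and the $h_e$, and substituting any other independent uniform signs in \eqref{eq:Jx}, gives another sample of the model.

\paragraph{Boxes.}
A \emph{direction} is a pair $(g,c)$, and we also regard it as the set of blocks of the form $(g,c,a,b)$. A \emph{$g$-box} is specified by two sign vectors $x_c^0,x_c^1$ in each of the $d$ directions $(g,c)$, and one sign vector in every other direction. For $\varepsilon\in\{0,1\}^d$, its \emph{corner} $\J^\varepsilon$ is given by \eqref{eq:Jx} with $x_c^{\varepsilon_c}$ in direction $(g,c)$. For a function $F$ of the couplings, put
\[
\nabla F=\sum_{\varepsilon\in\{0,1\}^d}(-1)^{|\varepsilon|}F(\J^\varepsilon),
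\qquad\text{and let}\qquad \xi_e=h_e(x_e^0-x_e^1).
\]
In a \emph{random} $g$-box all the sign vectors are independent and uniform. A box is \emph{tame} if all inner couplings at its corners are at most $\log n$ in absolute value. In that case $|\xi_e|\le2\log n$. If every corner has the law of the model, then the box is tame with probability $1-o(1)$.

\paragraph{The polynomial of a box.}
Let $\mathcal P$ be the algebra of real polynomials in variables $z_i$, $i\in S$, subject to $z_i^2=1$. For $P=\sum_{T\subseteq S}p_Tz^T$ define
\[
\varphi(P)=p_\emptyset,\qquad \|P\|_*=\sum_T|p_T|\,n^{-|T|/8}.
\]
So $\varphi$ is the expectation under independent uniform spins. Both $\varphi$ and $\|\cdot\|_*$ are multiplicative on polynomials in disjoint sets of variables, and
\begin{equation}\label{eq:norm}
\|P\|_*=|\varphi(P)|+\|P-\varphi(P)\|_*,\qquad \|z_iP\|_*\le2n^{1/8}\|P\|_* .
\end{equation}
Fix $g$. For a slot $v$, a vertex $a$ and a color $c\ni v$, let
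\[
L_{v,a,c}=\sum_{\omega\in\Omega_v}\omega_c\,z_{(g,v,a,\omega)} .
\]
The quadratic form of the pattern of $e=(g,\{v,w'\},a,b)$ is $q_e=L_{v,a,c}L_{w',b,c}$, where $c=\{v,w'\}$. To a $g$-box we associate the polynomial
\begin{equation}\label{eq:P}
P=\prod_c\delta_c,\qquad \delta_c=\sum_{e\in(g,c)}\xi_eq_e .
\end{equation}
The clusters are designed so that $\varphi$ detects whether all $k$ colors of a slot use the same vertex.

\begin{lemma}\label{lem:gadget}
There is a nonzero integer $\kappa$, depending only on $k$, with the following property. Let $B$ be a nonempty set of colors containing the slot $v$. Then $\varphi(\prod_{c\in B}L_{v,a,c})$ equals $\kappa$ if $|B|=k$, and equals $0$ otherwise.
\end{lemma}

The proof is in Section \ref{app:gadget}. Expanding \eqref{eq:P} gives one term for each choice of a block $e_c$ in every color. Call a slot \emph{consistent} for this choice if the $k$ blocks that involve it all use the same vertex there. By Lemma \ref{lem:gadget}, $\varphi(\prod_cq_{e_c})$ is $\kappa^{2k}$ if all slots are consistent, and $0$ otherwise. When all slots are consistent, admissibility says that $v$ and $v'$ carry the same vertex $a_v$, and that $a_1,\dots,a_k$ are pairwise adjacent. Hence
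\begin{equation}\label{eq:phiP}
\varphi(P)=\kappa^{2k}\sum_{(a_1,\dots,a_k)}\ \prod_{v,w\in[k]}\xi_{(g,\{v,w'\},a_v,a_w)},
\end{equation}
where the sum is over the ordered $k$-cliques of $G_g$. For a graph of type $0$, the gap makes all of $P$ small, and not only its constant term.

\begin{lemma}\label{lem:gap}
If $G_g$ has type $0$, then every tame $g$-box satisfies $\|P\|_*\le C(\log n)^d\,n^{-1/10}$.
\end{lemma}

This is proved in Section \ref{app:gap}. We next relate $P$ to the partition function. The following lemma, proved in Section \ref{app:expansion}, is the only place where $\beta<1$ is needed.

\begin{lemma}\label{lem:expansion}
There are a deterministic number $\oZ>0$ and linear functionals $\Lambda_0,\Lambda_1,\dots$ on $\mathcal P$, which depend only on the outer couplings, such that the following hold.
\begin{enumerate}
\item[(a)] $Z(\J)/\oZ=\sum_{D\ge0}\theta^D\Lambda_D(Q^D)$, where $Q=\sum_{ij\ \mathrm{inner}}J_{ij}z_iz_j$.
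\item[(b)] $\|\Lambda_D(P')\|_2\le C^{D+1}\|P'\|_*$ for every $D\ge0$ and every fixed $P'\in\mathcal P$.
\item[(c)] For each fixed $D$, both $Z(\J)/\oZ$ and $D!\,\Lambda_D(1)$ lie in $[n^{-1/200},n^{1/200}]$ with probability $1-o(1)$.
\end{enumerate}
\end{lemma}

The corners of a box share their outer couplings, and these are independent of the inner ones. Write $V=\nabla Z/\oZ$. Its leading term is identified in the next lemma, whose proof is in Section \ref{app:leading}.

\begin{lemma}\label{lem:leading}
Fix the inner couplings at the corners of a tame box. With respect to the outer couplings,
\[
\big\|\theta^{-d}V-d!\,\Lambda_d(1)\,\varphi(P)\big\|_2\le C\big(\|P-\varphi(P)\|_*+n^{-1/8}|\varphi(P)|\big).
\]
\end{lemma}

We also need a standard consequence of the Cauchy-Schwarz inequality, which appears in \cite{Erd64} and, as a decoupling inequality, in \cite{CTV06}. A proof is included in Section \ref{app:box}.

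\begin{lemma}\label{lem:box}
Let $X_c^0,X_c^1$, $c\in[d]$, be independent, with $X_c^1$ distributed as $X_c^0$. For every measurable set $\mathcal E$,
\[
\pr\big((X_1^{\varepsilon_1},\dots,X_d^{\varepsilon_d})\in\mathcal E\text{ for all }\varepsilon\in\{0,1\}^d\big)\ge\pr\big((X_1^0,\dots,X_d^0)\in\mathcal E\big)^{2^d}.
\]
\end{lemma}

\paragraph{The size of the alternating sum.}
We can now show that $|V|$ reveals the type of the graph.

\begin{lemma}\label{lem:dichotomy}
For every $\eta>0$ there is an $R$ such that a random $g$-box satisfies
\begin{align*}
\pr\big(|V|>\theta^dn^{-1/20}\big)&=o(1)&&\text{if $G_g$ has type $0$,}\\
\pr\big(|V|\le\theta^dn^{-1/100}\big)&\le\eta+o(1)&&\text{if $G_g$ has type $1$.}
\end{align*}
\end{lemma}

\begin{proof}
For type $0$ we have $\varphi(P)=0$ by \eqref{eq:phiP}. The claim follows from Lemmas \ref{lem:gap} and \ref{lem:leading} and Markov's inequality.

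For type $1$ the terms other than the cliques may be large, and we remove them by decoupling. Fix one ordered $k$-clique in each of the $R$ copies that make up $G_g$. Call the blocks that these cliques contribute to \eqref{eq:phiP} \emph{special}. There are $R$ special blocks in each color. Let $U_c$ be the restriction of $x_c^0$ to the special blocks, and condition on everything except $U=(U_c)_c$.

Let $F$ be any function of the couplings, and regard $\nabla F$ as a function of $U$. Each corner other than $\varepsilon=0$ does not depend on some $U_c$. Hence, for independent copies $U_c^0,U_c^1$,
\[
\sum_\varepsilon(-1)^{|\varepsilon|}(\nabla F)(U^\varepsilon)=\nabla^*F .
\]
Here $\nabla^*$ refers to the box whose two sign vectors in direction $(g,c)$ equal $U_c^0$ and $U_c^1$ on the special blocks, and equal $x_c^0$ elsewhere. Apply Lemma \ref{lem:box} conditionally, and then Jensen's inequality. For every Borel set $\mathcal T\subseteq\mathbb R$ this gives
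\begin{equation}\label{eq:decouple}
\pr(\nabla F\in\mathcal T)^{2^d}\le\pr\big(\nabla^*F\text{ is a signed sum of $2^d$ elements of }\mathcal T\big).
\end{equation}

Each corner of the new box has the law of the model. Let $P^*$ be its polynomial, and $V^*=\nabla^*Z/\oZ$. In this box $\xi_e=0$ unless $e$ is special, so \eqref{eq:phiP} gives
\begin{equation}\label{eq:Y}
\varphi(P^*)=\kappa^{2k}Y,\qquad Y=\sum_{\iota=1}^R\prod_c\xi_{e(c,\iota)},
\end{equation}
where $e(c,\iota)$ is the special block of color $c$ in copy $\iota$. The $R$ summands are iid and symmetric. They have a positive finite variance, and their law does not depend on $m$ or $R$. By the central limit theorem we can choose $R$ so that $\pr(|Y|\le1)\le\eta^{2^d}$.

The polynomial $P^*$ has bounded degree in a bounded number of variables. If the box is tame, its coefficients are $O((\log n)^d)$. Thus $\|P^*-\varphi(P^*)\|_*=O((\log n)^dn^{-1/8})$. By Lemma \ref{lem:leading}, with probability $1-o(1)$,
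\[
\big|\theta^{-d}V^*-d!\,\Lambda_d(1)\,\kappa^{2k}Y\big|\le n^{-1/10}.
\]
Together with Lemma \ref{lem:expansion}(c), this shows that $\pr(|V^*|\le2^d\theta^dn^{-1/100})\le\eta^{2^d}+o(1)$. Now apply \eqref{eq:decouple} with $F=Z/\oZ$ and $\mathcal T=[-\theta^dn^{-1/100},\theta^dn^{-1/100}]$.
\end{proof}

Run $\A$ at the corners of a box, with fresh coins at each corner. Call a corner \emph{correct} if the answer meets the required accuracy. Call the box \emph{flat} if the answers satisfy
\begin{equation}\label{eq:flat}
\Big|\sum_\varepsilon(-1)^{|\varepsilon|}\A(\J^\varepsilon)\Big|\le n^{-d/2-1/40}\max_\varepsilon|\A(\J^\varepsilon)| .
\end{equation}
A $g$-box is \emph{misleading} if all its corners are correct, and yet it is flat although $G_g$ has type $1$, or it is not flat although $G_g$ has type $0$.

Suppose that all corners are correct, and that the bounds on $Z/\oZ$ in Lemma \ref{lem:expansion}(c) hold at each of them. Divide \eqref{eq:flat} by $\oZ$. The left side is then within $2^dn^{-d-1+1/200}$ of $|V|$. The right side lies between $\frac12n^{-d/2-3/100}$ and $2n^{-d/2-1/50}$. Since $\theta^d=\beta^dn^{-d/2}$, Lemma \ref{lem:dichotomy} gives the following.
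\begin{equation}\label{eq:star}
\begin{gathered}
\text{For every $\eta>0$ there is an $R$ such that a random $g$-box}\\
\text{is misleading with probability at most $\eta+o(1)$.}
\end{gathered}
\end{equation}

\paragraph{From boxes to a short list.}
The last step uses only \eqref{eq:star}, and the fact that each query is correct with probability at least $p$. Fix an integer $s>dL^{2^{d+1}}$. Sample $\J^\circ$ and the $h_e$, and sample $s$ independent uniform sign vectors in each of the $rd$ directions. By \eqref{eq:Jx}, each point of the grid $\mathcal G=[s]^{rd}$ determines a sample of the model. Run $\A$ at every point.

Choosing two distinct indices in each direction $(g,c)$, and one index in each other direction, gives a random $g$-box with corners in $\mathcal G$. The number of such boxes depends only on $s,r,d$. So \eqref{eq:star} lets us fix $R$ such that, for large $m$, the probability that some box of the grid is misleading is at most $p/4$.

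Call $b\in\{0,1\}^r$ \emph{plausible} if some set $\mathcal G_b\subseteq\mathcal G$ of density at least $p/2$ has the following property. For every $g$, the $g$-boxes with all corners in $\mathcal G_b$ are all flat if $b_g=0$, and are all not flat if $b_g=1$. The grid has bounded size, so the plausible vectors can be found by exhaustive search.

The set of correct points has expected density at least $p$. It therefore has density at least $p/2$ with probability at least $p/2$. If this happens and no box is misleading, then the vector of types is plausible. Hence the vector of types is plausible with probability at least $p/4$.

On the other hand, there are always fewer than $L$ plausible vectors. To see this, note first that a subset of $\mathcal G$ of density at least $L^{-2}$ contains a $g$-box for every $g$. Indeed, fix the coordinates outside the directions $(g,c)$ so that the density in the remaining $[s]^d$ is at least $L^{-2}$. Draw two independent uniform indices in each of these $d$ directions. By Lemma \ref{lem:box}, all corners lie in the subset with probability at least $L^{-2^{d+1}}$. This exceeds $d/s$, which bounds the probability that the two indices coincide in some direction.

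Now let $b$ and $b'$ be plausible, with $b_g\ne b'_g$. A $g$-box in $\mathcal G_b\cap\mathcal G_{b'}$ would be both flat and not flat. So this intersection has density less than $L^{-2}$. If there were $L$ plausible vectors, the union of their sets would have density at least $Lp/2-\binom L2L^{-2}>1$, which is impossible.

Repeat the whole experiment $m$ times independently, and output the vectors that are plausible in at least $pm/8$ repetitions. There are at most $8L/p\le\ell$ of them. By the Chernoff bound, the vector of types is omitted with probability at most $e^{-pm/32}$. Each repetition makes a bounded number of queries and takes time $O(n^{C_4\alpha})$ for an absolute constant $C_4$. This proves Proposition \ref{prop:main}, and with it Theorem \ref{thm:main}. \qed

\section{Average-Case Hardness for Rademacher Couplings at All Temperatures}\label{sec:exact}

\subsection{Model and the Main Result}

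In this section the couplings are Rademacher. Let $M=\binom n2$, and define
\[
Z_\lambda(\J)=\sum_{\sigma\in\{-1,1\}^n}\lambda^{|\{i<j\,:\,J_{ij}\sigma_i\sigma_j=-1\}|}.
\]
Then $Z(\J)=e^{\beta M/\sqrt n}Z_\lambda(\J)$ with $\lambda=e^{-2\beta/\sqrt n}$. In the spirit of the finite-precision model of \cite{GK21}, we replace this Boltzmann weight by a rational number and ask for the exact value of the resulting sum.

\begin{theorem}\label{thm:exact}
Assume Hypothesis \ref{hyp}. Let $\lambda_n\in(0,1)$ be rational numbers, computable in time polynomial in $n$, with $\lambda_n\to1$. Then every polynomial time algorithm $\A$ satisfies
\[
\liminf_{n\to\infty}\ \pr\big(\A(\J)=Z_{\lambda_n}(\J)\big)=0 .
\]
\end{theorem}

For any $\beta>0$, one may take for $\lambda_n$ an efficiently computed $N$-bit approximation of $e^{-2\beta/\sqrt n}$ from below, with $\log_2n\le N\le n^{O(1)}$. The theorem also shows that listing the number of configurations at each energy is hard on average, since these numbers determine $Z_\lambda$.

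\subsection{Proof of Theorem \ref{thm:exact}}

We keep the construction of Section \ref{sec:approx}, and now call a corner correct if the answer is exact. It suffices to give a definition of flatness that can be checked in polynomial time and satisfies \eqref{eq:star}. The list construction and the search for a clique then apply without change.

Write $(1-\lambda_n)/(1+\lambda_n)=\mu/\nu$ with coprime positive integers $\mu,\nu$. Since $\lambda_n\to1$, we have $\nu\to\infty$. Put $t_{ij}=J_{ij}\sigma_i\sigma_j$. The weight of the pair $ij$ in $Z_{\lambda_n}$ is
\[
\frac{1+\lambda_n}{2\nu}(\nu+\mu t_{ij})=\frac{1+\lambda_n}{2\nu}\,t_{ij}\,(\mu+\nu t_{ij}).
\]
Our $n$ is odd, so $\prod_{i<j}t_{ij}=\prod_{i<j}J_{ij}$ does not depend on $\sigma$. Thus $Z_{\lambda_n}(\J)$ is a known nonzero rational multiple of
\[
I(\J)=2^{-n}\sum_\sigma\prod_{i<j}(\mu+\nu J_{ij}\sigma_i\sigma_j)=\mu^Mf_\J(\nu/\mu),
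\qquad f_\J(y)=2^{-n}\sum_\sigma\prod_{i<j}(1+yJ_{ij}\sigma_i\sigma_j).
\]
The polynomial $f_\J$ has integer coefficients and degree at most $M$, so $I(\J)$ is an integer. Convert each answer of $\A$ into a proposed value of $I$. Call a box \emph{flat} if the alternating sum of these values is an integer multiple of $\nu^{d+1}$.

Consider a $g$-box and a fixed $\sigma$. The alternating sum of $\prod_{i<j}(1+yJ_{ij}\sigma_i\sigma_j)$ over the corners factorizes. The couplings outside the blocks of $G_g$ give a factor $1+O(y)$. Each color $c$ gives a difference of two products, which is $y\,\delta_c(\sigma)+O(y^2)$. Averaging over $\sigma$, we see that the alternating sum of the polynomials $f_{\J^\varepsilon}$ is $y^d\varphi(P)+O(y^{d+1})$. Therefore
\begin{equation}\label{eq:mod}
\nabla I\equiv\mu^{M-d}\nu^d\varphi(P)\pmod{\nu^{d+1}} .
\end{equation}
As $\mu$ and $\nu$ are coprime, $\nu^{d+1}$ divides $\nabla I$ if and only if $\nu$ divides $\varphi(P)$.

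If $G_g$ has type $0$, then $\varphi(P)=0$ by \eqref{eq:phiP}, and no $g$-box is misleading. If $G_g$ has type $1$, apply \eqref{eq:decouple} with $F=I$ and $\mathcal T=\nu^{d+1}\mathbb Z$. Using \eqref{eq:mod} for the decoupled box, and \eqref{eq:Y}, we get
\[
\pr\big(\nu^{d+1}\mid\nabla I\big)^{2^d}\le\pr\big(\nu\mid\kappa^{2k}Y\big).
\]
Here $Y$ is an integer with $|Y|\le2^dR$. Since $\nu\to\infty$, the right side equals $\pr(Y=0)$ for large $m$. This is at most $\eta^{2^d}$ when $R$ is large, which proves \eqref{eq:star}. \qed

\section{Average-Case Hardness of Approximating the Permanent}\label{sec:perm}

\subsection{Model and the Main Result}

Let $B$ be uniform on $\{0,1\}^{n\times n}$. Its permanent is the number of perfect matchings of a random bipartite graph. The algorithm of \cite{JSV04} approximates it to relative error $n^{-K}$ in time $n^{O(K)}$, for every $K\ge1$ and every input. The exponent has to grow with $K$, even on random inputs.

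\begin{theorem}\label{thm:perm}
Assume Hypothesis \ref{hyp}. For every $\alpha\ge1$ there is a constant $K$ such that every algorithm $\A$ running in time $O(n^\alpha)$ satisfies
\[
\liminf_{n\to\infty}\ \pr\big(|\A(B)-\per B|\le n^{-K}\per B\big)=0 .
\]
\end{theorem}

\subsection{Proof of Theorem \ref{thm:perm}}

Write $B_{ij}=(1+J_{ij})/2$ with Rademacher $J_{ij}$, and let $Z(\J)=2^n\per B$. The sites are now the $n$ rows and the $n$ columns, and a coupling joins a row to a column. We place the clusters of the unprimed slots among the rows, and those of the primed slots among the columns. Blocks, patterns and boxes are defined as before. We set $\theta=1/n$.

Let $\mathcal P$ be the algebra of polynomials in $z_i$, $i\in S$, subject now to $z_i^2=0$. Put $y_i=z_i-1$. The products $y^T$, $T\subseteq S$, form a basis. For $P=\sum_Tp_Ty^T$ define $\varphi(P)=p_\emptyset$ and $\|P\|_*=\sum_T|p_T|n^{-|T|/8}$. These are again multiplicative on polynomials in disjoint sets of variables. Moreover,
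\[
z_iy^T=y^{T\cup\{i\}}+y^T\quad(i\notin T),\qquad z_iy^T=-y^T-y^{T\setminus\{i\}}\quad(i\in T),
\]
so \eqref{eq:norm} remains true. The proof of Lemma \ref{lem:gadget} in Section \ref{app:gadget} covers this algebra as well. The remaining input is the following lemma, proved in Section \ref{app:perm}.

\begin{lemma}\label{lem:perm}
With these definitions, the statement of Lemma \ref{lem:expansion} holds with $\oZ=n!$.
\end{lemma}

The proofs of Lemmas \ref{lem:gap}, \ref{lem:leading} and \ref{lem:dichotomy} use only the facts just listed and the inequality $\theta\le n^{-1/2}$. So these lemmas hold for the permanent. In the definition \eqref{eq:flat} of flatness, replace $n^{-d/2}$ by $\theta^d=n^{-d}$. The error $2^dn^{-d-1+1/200}$ made by correct answers is still much smaller than $\theta^dn^{-1/20}$. Thus \eqref{eq:star} holds, and the theorem follows as in Section \ref{sec:approx}. \qed

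\section{Conclusion and Future Work}\label{sec:conclusion}

We have shown that, under Hypothesis \ref{hyp}, polynomial time yields only logarithmically many digits of the high-temperature SK partition function, and of the permanent of a random $0/1$ matrix. We have also shown that exact computation with Rademacher couplings is hard on average at every temperature. Several questions remain open.

The first concerns approximation at low temperature. Our proof needs the correlation of a set of spins to decay polynomially in $n$, at a rate proportional to the size of the set. This is not expected to hold for $\beta>1$, and we do not know whether Theorem \ref{thm:main} extends to that phase. Hardness of constant-factor approximation for $\beta>1$, and of finding a ground state, are not addressed by our method.

The second is whether Theorem \ref{thm:exact} can be based on $P\ne\#P$ or its randomized analogue, as in the Gaussian case. A box with $d$ directions has $2^d$ corners, so a polynomial time reduction of our kind reaches only terms of logarithmic order in the expansion of $Z$. It would also be interesting to lower the success probability from an arbitrary constant to an inverse polynomial.

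The third is the exact dependence on the accuracy. Proposition \ref{prop:main} uses relative error $n^{-K}$ to treat cliques of size about $\sqrt K$, while the algorithms take time $n^{O(K)}$. We do not know whether the optimal exponent is linear in $K$.

\section{Appendix: Proofs of the Technical Lemmas}

\subsection{Proof of Lemma \ref{lem:gadget}}\label{app:gadget}

\begin{proof}
Write $L_c=L_{v,a,c}$, and write $z_\omega$ for the variables of the cluster. Let $\psi(t)=\varphi(e^{tz_\omega})$. Thus $\psi(t)=\cosh t$ for the SK model, and $\psi(t)=1+t$ for the permanent. Let $\kappa_j$ be the $j$th derivative of $\log\psi$ at $0$. In the first case $\kappa_k$ is, up to sign, a tangent number, since $k$ is even. In the second case $\kappa_k=-(k-1)!$. In both cases it is a nonzero integer.

Introduce commuting variables $t_c$, $c\ni v$, with $t_c^2=0$, and put $\tau_\omega=\sum_ct_c\omega_c$. By multiplicativity of $\varphi$,
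\[
\sum_Bt^B\varphi\Big(\prod_{c\in B}L_c\Big)=\varphi\Big(\exp\sum_ct_cL_c\Big)=\prod_{\omega\in\Omega_v}\psi(\tau_\omega).
\]
Since $\tau_\omega^j/j!=\sum_{|B|=j}t^B\omega^B$, the logarithm of the right side is
\[
\sum_{B\ne\emptyset}\kappa_{|B|}\,t^B\sum_{\omega\in\Omega_v}\omega^B .
\]
The inner sum equals $2^{k-1}$ if $|B|=k$, and vanishes for every other nonempty $B$. So the right side is $\exp(\kappa\prod_ct_c)=1+\kappa\prod_ct_c$, with $\kappa=2^{k-1}\kappa_k$. Comparing coefficients proves the lemma.
\end{proof}

\subsection{Proof of Lemma \ref{lem:gap}}\label{app:gap}

\begin{proof}
Fix a choice $(e_c)_c$ of one block in each color, and let $u$ be the number of inconsistent slots. For at least $k-u$ indices $v\in[k]$, both $v$ and $v'$ are consistent. By admissibility, the vertices at these slots form a clique of size at least $k-u$. Since $G_g$ has type $0$, it follows that $u\ge k/2$.

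Let $t$ be the total number of clusters that the choice uses at inconsistent slots. Then $t\ge2u\ge k$. The product $\prod_cq_{e_c}$ factorizes over clusters. Each factor has bounded degree and bounded coefficients, and involves $2^{k-1}$ variables. By Lemma \ref{lem:gadget}, the $t$ factors at inconsistent slots have no constant term. Hence $\|\prod_cq_{e_c}\|_*\le Cn^{-t/8}$.

A choice is determined by a partition of the $k$ colors at each slot, together with a vertex for each part. The number of choices with given $u$ and $t$ is therefore $O(m^{2k-u+t})=O(m^{3t})$. Also $m^3\le n^{3/40}$, and $|\xi_e|\le2\log n$ in a tame box. Summing over the boundedly many pairs $(u,t)$, we obtain
\[
\|P\|_*\le C(\log n)^d\max_{t\ge k}n^{3t/40-t/8}=C(\log n)^dn^{-k/20}.
\]
The lemma follows since $k\ge2$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:expansion}}\label{app:expansion}

\begin{proof}
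Let $M_o$ be the number of outer couplings, and put
\[
\oZ=2^n\big(\E e^{\theta J_{12}}\big)^{M_o},\qquad
\Lambda(P')=\frac1{\oZ}\sum_\sigma P'(\sigma)\exp\Big(\theta\sum_{ij\ \mathrm{outer}}J_{ij}\sigma_i\sigma_j\Big),\qquad
\Lambda_D=\frac{\Lambda}{D!}.
\]
Then $Z/\oZ=\Lambda(e^{\theta Q})$, which is (a).

For (b), it suffices to show that $\E\,\Lambda(z^T)^2\le Cn^{-|T|/4}$ for all $T\subseteq S$. For two configurations $\sigma,\sigma'$, let $\tau_i=\sigma_i\sigma_i'$. We have
\[
\frac{\E\exp\big(\theta J_{ij}(\sigma_i\sigma_j+\sigma_i'\sigma_j')\big)}{(\E e^{\theta J_{ij}})^2}=\gamma\,(1+\rho\,\tau_i\tau_j).
\]
Here $(\gamma,\rho)=(1,\tanh^2\theta)$ in the Rademacher case, and $(\gamma,\rho)=(\cosh\theta^2,\tanh\theta^2)$ in the Gaussian case. In both cases $0\le\rho\le\beta^2/n$ and $\gamma^{M_o}\le e^{1/4}$. Expand the product over the outer pairs, and average over $\tau$. This gives
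\[
\E\,\Lambda(z^T)^2\le e^{1/4}\sum_F(\beta^2/n)^{|F|},
\]
where $F$ ranges over the edge sets on $[n]$ whose set of odd-degree vertices is $T$.

Every such $F$ is an edge-disjoint union of cycles and of $|T|/2$ paths that pair up the elements of $T$. The total weight of the paths between two given vertices is at most
\[
\sum_{j\ge1}n^{j-1}(\beta^2/n)^j\le\frac1{(1-\beta^2)n}.
\]
The total weight of all sets of distinct cycles is at most $\exp(\sum_{j\ge3}\beta^{2j}/2j)\le(1-\beta^2)^{-1/2}$. There are at most $|T|^{|T|/2}$ pairings. Hence
\[
\E\,\Lambda(z^T)^2\le C\Big(\frac{|S|}{(1-\beta^2)n}\Big)^{|T|/2}\le Cn^{-|T|/4},
\]
because $|S|=O(n^{1/40})$.

For (c) we use a theorem of Aizenman, Lebowitz and Ruelle \cite{ALR87}. For $\beta<1$ and either coupling law, it states that $\log Z-n\log2-\beta^2n/4$ converges in distribution to a Gaussian variable. We have $M_o=n^2/2-O(n)$ and $\log\E e^{\theta J_{12}}=\theta^2/2+O(\theta^4)$, so $\log\oZ=n\log2+\beta^2n/4+O(1)$. Thus $\log(Z/\oZ)$ is tight. Finally, $D!\,\Lambda_D(1)=\Lambda(1)$, and
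\[
\big|\log(Z/\oZ)-\log\Lambda(1)\big|\le\theta\sum_{ij\ \mathrm{inner}}|J_{ij}| .
\]
The right side tends to zero in probability.
\end{proof}

\subsection{Proof of Lemma \ref{lem:leading}}\label{app:leading}

\begin{proof}
Let $Q_1$ be the form $Q$ of Lemma \ref{lem:expansion} at the corner $(1,\dots,1)$. For $t\in[0,1]^d$, let $Q(t)=Q_1+\sum_ct_c\delta_c$. The corner $\varepsilon$ corresponds to $t_c=1-\varepsilon_c$. Applying the fundamental theorem of calculus in each coordinate gives $\nabla(Q^D)=0$ for $D<d$, and
\[
\nabla(Q^{d+j})=(d+j)_d\int_{[0,1]^d}P\,Q(t)^j\,dt\qquad(j\ge0).
\]
By Lemma \ref{lem:expansion}(a),
\[
\theta^{-d}V=d!\,\Lambda_d(P)+\sum_{j\ge1}\theta^j(d+j)_d\int_{[0,1]^d}\Lambda_{d+j}\big(P\,Q(t)^j\big)\,dt .
\]

The form $Q(t)$ is a convex combination of the forms at the corners. Since the box is tame, the absolute values of its coefficients sum to at most $|S|^2\log n\le m^3$. By \eqref{eq:norm}, $\|P\,Q(t)^j\|_*\le(4m^3n^{1/4})^j\|P\|_*$. Moreover $\theta m^3n^{1/4}\le n^{-7/40}$. By Lemma \ref{lem:expansion}(b), the sum over $j\ge1$ therefore has $L^2$ norm at most
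\[
\|P\|_*\sum_{j\ge1}(d+j)^dC^{d+j+1}\big(4n^{-7/40}\big)^j=O\big(n^{-1/8}\|P\|_*\big).
\]
Lemma \ref{lem:expansion}(b) also gives $\|\Lambda_d(P)-\Lambda_d(1)\varphi(P)\|_2\le C\|P-\varphi(P)\|_*$. These two bounds and the identity in \eqref{eq:norm} prove the lemma.
\end{proof}

\subsection{Proof of Lemma \ref{lem:box}}\label{app:box}

\begin{proof}
Let $p_j$ be the probability that $\mathcal E$ contains all $2^j$ points for which $\varepsilon_{j+1}=\dots=\varepsilon_d=0$. For $j<d$, let $W$ be the conditional probability of this event given all variables other than $X_{j+1}^0$ and $X_{j+1}^1$. Then $p_j=\E W$ and $p_{j+1}=\E W^2\ge p_j^2$. Hence $p_d\ge p_0^{2^d}$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:perm}}\label{app:perm}

\begin{proof}
Expanding the permanent of the matrix $(1+J_{ij})$ gives $Z(\J)=\sum_F(n-|F|)!\,\J^F$. The sum is over all matchings $F$ between rows and columns. Call a matching inner, or outer, if all of its entries are. Write $S(F)$ for the set of sites that $F$ covers. For $D\le n$ define
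\[
\Lambda_D(z^T)=\frac1{D!}\sum_{\substack{F\ \mathrm{outer},\ |F|\le n-D\\ S(F)\cap T=\emptyset}}w_{D,|F|}\,\J^F,
\qquad w_{D,f}=\frac{n^D(n-D-f)!}{n!},
\]
and let $\Lambda_D=0$ for $D>n$. Since $z_i^2=0$, the polynomial $Q^D/D!$ is the sum of $\J^Fz^{S(F)}$ over the inner matchings of size $D$. Splitting each matching into its inner and outer parts proves (a).

For (b), note that the contribution of $F$ to $\Lambda_D$ is a multiple of evaluation at the point $z_i=\mathbf 1\{i\notin S(F)\}$, applied to multilinear polynomials. At this point $y^T$ equals $(-1)^{|T|}\mathbf 1\{T\subseteq S(F)\}$. There are $(n)_f^2/f!$ matchings of size $f$, and the fraction of them that cover $T$ is at most $(f/n)^{|T|}$. Also,
\[
w_{D,f}=\frac{n^D}{(n)_f\,(n-f)_D}\le\frac{(f+D)^D}{(n)_f},
\]
because $n/(n-x+1)\le x$ for $1\le x\le n$. The monomials $\J^F$ are orthonormal. So, with $j=|T|+2D$,
\[
\E\,\Lambda_D(y^T)^2\le\frac{n^{-|T|}}{D!^2}\sum_{f\ge0}\frac{(f+D)^j}{f!}\le\frac{n^{-|T|}\,j!\,e^{D+e}}{D!^2},
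\]
where we used $x^j\le j!\,e^x$. Finally, $j!\le2^j\,|T|!\,(2D)!\le16^DD!^2(2|S|)^{|T|}$. Hence $\E\,\Lambda_D(y^T)^2\le C^{D+1}n^{-|T|/4}$, which gives (b).

For (c), fix $D$, and compare $D!\,\Lambda_D(1)$ with $W=\prod_{i,j}(1+J_{ij}/n)$, degree by degree in $\J$. In degree $f$, their squared $L^2$ norms are at most $(f+D)^{2D}/f!$ and $1/f!$ respectively. For fixed $f$, all but a fraction $o(1)$ of the sets of $f$ entries are outer matchings, and $w_{D,f}=(1+o(1))n^{-f}$. So the difference of the two parts of degree $f$ tends to zero in $L^2$. By dominated convergence, $\|D!\,\Lambda_D(1)-W\|_2\to0$. The same argument with $D=0$ and $S=\emptyset$ shows that $\|Z/n!-W\|_2\to0$. Since
\[
\log W=\frac1n\sum_{i,j}J_{ij}-\frac12+O(1/n)
\]
converges in distribution to a Gaussian variable, (c) follows.
\end{proof}

\end{document}
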